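\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{df}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\dd}{\,{\rm d}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\BS}{\mathrm{BS}_\Omega}
\newcommand{\Os}{\mathrm{Os}}
\newcommand{\Wz}{{}_0W^{1,1}}

\begin{document}

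\title{Measures as initial vorticity for viscous flows\\ with a free surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a bounded two-dimensional body of viscous incompressible fluid with a free surface, with or without surface tension. We prove that the Cauchy problem is locally well-posed when the initial vorticity is an arbitrary finite measure. The data may thus contain vortex sheets and point vortices of any circulation, and infinitely many vortices may accumulate at the surface. Uniqueness holds among the solutions that approach, as $t\to0$, the sum of the Lamb--Oseen vortices generated by the atoms. To our knowledge, all earlier well-posedness results for this problem produce a velocity in $L^1_t\mathrm{Lip}_x$, which excludes even one weak point vortex. Our solutions do not have this regularity in general, and yet their free surface stays of class $C^1$. The proof subtracts the Navier--Stokes flow generated in the whole plane by the vorticity and its mirror image. We show that the stress exerted by this flow on the surface satisfies a Dini condition in time.
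\end{abstract}

\section{Introduction and main results}\label{sec1}

A vortex that travels beneath the surface of a liquid deforms that surface, and the curved surface in turn produces vorticity. This coupling is responsible for the scars and dimples seen in the wake of ships, and it has been widely studied by experiments and simulations \cite{OL,Sar}. In theoretical work the submerged structure is usually idealized as a point vortex. For a perfect fluid this leads to the water wave equations with point vortices, whose Cauchy problem is treated in \cite{Su,Wan}. In a viscous fluid a point vortex spreads at once, so the idealization has to be placed in the initial data. One is then led to ask whether the free boundary problem for the Navier--Stokes equations can be solved when the initial vorticity is a measure.

In the absence of a free surface the answer is known. In $\R^2$, existence for all finite measures is due to Cottet \cite{Co}, Giga, Miyakawa and Osada \cite{GMO}, and Kato \cite{Ka}, and uniqueness to Gallay and Wayne \cite{GW} and Gallagher and Gallay \cite{GG}. In a half-plane with a no-slip wall, Abe \cite{Abe} treated measures with small atomic part. One vortex of any circulation was handled by Dalibard and Gallay \cite{DG} and by Wang, Yue and Zhang \cite{WYZ}, and arbitrary measures very recently by Tan, Wang and Wu \cite{TWW}.

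The free boundary problem is quasilinear, and its theory is confined to much smoother data. It starts with the works of Solonnikov \cite{So} and Beale \cite{Be}; the $L^p$ theory, including surface tension, is presented in \cite{PS,Sh}. The roughest data we know of appear in the works of Danchin, Hieber, Mucha and Tolksdorf \cite{DHMT}, Ogawa and Shimizu \cite{OS}, and Shibata and Watanabe \cite{SW}, on a half-space without surface tension. In dimension two they reach small velocities in the critical spaces $\dot B^{2/q-1}_{q,1}$, $1<q<4$. In all these results $\nabla u\in L^1_tL^\infty_x$, and this bound is what controls the geometry. It fails for a point vortex of any nonzero circulation, since $\|\nabla u(t)\|_{L^\infty}$ is then of order $1/t$. For a general measure the loss of integrability may occur at points arbitrarily close to the surface.

The purpose of this paper is to solve the free boundary problem for {\em every} finite measure. We make no assumption on its size, on its atoms, or on the way it concentrates near the surface.

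\subsection{Formulation of the problem}

Let $\Omega\subset\R^2$ be a bounded connected open set with $C^\infty$ boundary $\Gamma$ and outer normal $n$. We write $x^\perp=(-x_2,x_1)$ and $d(x)=\operatorname{dist}(x,\Gamma)$. A prime denotes the arclength derivative along $\Gamma$ in the direction $n^\perp$, so that $(n^\perp)'=-\kappa n$, where $\kappa$ is the curvature. We normalize density and viscosity to one and let $\sigma\ge0$ be the surface tension coefficient. With $\bS(u,p)=\nabla u+\nabla u^\top-pI$, the equations in the fluid domain $\Omega(t)$ are
\begin{equation}\label{NS}
\begin{aligned}
 \partial_tu+u\cdot\nabla u&=\div\bS(u,p),\qquad \div u=0&&\text{in }\Omega(t),\\
 \bS(u,p)\,n_t&=-\sigma\kappa_t\,n_t&&\text{on }\Gamma(t)=\partial\Omega(t).
\end{aligned}
\end{equation}
Here $n_t$ and $\kappa_t$ are the normal and the curvature of $\Gamma(t)$. The curve $\Gamma(t)$ is transported by $u$, and $\Omega(0)=\Omega$. Uniform gravity can be removed by passing to a freely falling frame.

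Let $\cG_\Omega$ be the Green function of $\Delta$ with Dirichlet condition. We consider the initial data
\begin{equation}\label{data}
 u_0=\BS[\mu]+w_0,\qquad \BS[\mu]=\nabla^\perp\int_\Omega \cG_\Omega(\cdot,y)\dd\mu(y).
\end{equation}
Here $\mu$ is a finite signed measure on the open set $\Omega$, with total variation $\|\mu\|$, and $w_0\in B^0_{2,1}(\Omega)$ is divergence-free. The field $\BS[\mu]$ has vorticity $\mu$ and is tangent to $\Gamma$. The term $w_0$ allows us to prescribe the normal velocity and the circulations around the holes of $\Omega$. No compatibility condition is imposed.

We denote by $(\alpha_i,x_i)$ the masses and positions of the atoms of $\mu$. With $K(x)=x^\perp/(2\pi|x|^2)$ and $G_t(x)=(4\pi t)^{-1}e^{-|x|^2/(4t)}$, the associated Lamb--Oseen vortices are
\begin{equation}\label{oseen}
 V_i(t,x)=\alpha_i\,(K*G_t)(x-x_i),\qquad u^{\Os}=\sum_iV_i .
\end{equation}

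\subsection{Function spaces and notion of solution}

We write $H^r=H^r(\Omega)$ and $B^r=B^r_{2,1}(\Omega)$, and similarly $H^r(\Gamma)$, $B^r(\Gamma)$. The following facts are standard \cite{BCD,Tr}. The spaces $B^r$ are real interpolation spaces of the scale $H^r$, and $H^{-r}$ is the dual of $H^r$ when $|r|<\frac12$. The trace maps $B^r$ into $B^{r-1/2}(\Gamma)$ for $r>\frac12$, and $B^{1/2}$ into $L^2(\Gamma)$. Harmonic extension maps $B^r(\Gamma)$ into $B^{r+1/2}$ for $r>0$. The spaces $B^1$ and $B^{1/2}(\Gamma)$ are algebras of continuous functions, and for $-\frac12<s\le0$,
\begin{equation}\label{prod}
\begin{gathered}
 B^1\cdot B^s\subset B^s,\qquad B^1\cdot B^{1+s}\subset B^{1+s},\qquad B^{1+s}\cdot B^0\subset B^s,\\
 B^{1/2}(\Gamma)\cdot B^{1/2+s}(\Gamma)\subset B^{1/2+s}(\Gamma),\qquad B^{1+s}\cdot L^2\subset B^s\ \text{ if }s<0 .
\end{gathered}
\end{equation}
Finally,
\begin{equation}\label{GN}
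 \|f\|_{B^0}\lesssim\|f\|_{L^{4/3}}^{1/2}\|f\|_{W^{1,4/3}}^{1/2},\qquad \|f\|_{B^1}\lesssim\|f\|_{L^2}+\|\nabla f\|_{B^0}.
\end{equation}
We always have $0<T\le1$, and we abbreviate $L^p(0,T;Y)$ as $L^pY$. The notation $\Wz Y$ stands for the functions of $W^{1,1}(0,T;Y)$ that vanish at $t=0$.

Lagrangian coordinates are too singular inside the fluid. We therefore follow the particles only on the surface, and we extend their motion harmonically. Let $\cB_T$ be the space of vector fields $b\in L^1B^2\cap L^2B^1$ that are harmonic in $x$, with the norm of this intersection. For $b\in\cB_T$ we set
\[
 X(t,x)=x+\int_0^tb(t',x)\dd t',\qquad A=(\nabla X)^{-1},\qquad Z=\operatorname{cof}\nabla X .
\]
A subscript $X$ on a differential operator means that $\partial_j$ is replaced by $\sum_kA_{kj}\partial_k$.

\begin{df}\label{def:sol}
A solution of \eqref{NS}, \eqref{data} on $[0,T]$ is a triple $(b,U,P)$ with
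\[
 b\in\cB_T,\qquad U\in W^{1,1}B^{-1/4}\cap L^1B^{7/4},\qquad P\in L^1B^{3/4},
\]
such that each $X(t)$ is a $C^1$ diffeomorphism of $\overline\Omega$ onto its image, $U(0)=u_0$, and
\begin{equation}\label{NSX}
\begin{aligned}
 \partial_tU+(U-b)\cdot\nabla_XU&=\div_X\bS_X(U,P),&\div_XU&=0&&\text{in }\Omega,\\
 \bS_X(U,P)\,Zn&=\sigma\,(X'/|X'|)',& b&=U&&\text{on }\Gamma .
\end{aligned}
\end{equation}
\end{df}

This is \eqref{NS} for $\Omega(t)=X(t,\Omega)$, $u\circ X=U$ and $p\circ X=P$.

\subsection{Statement of the main results}

\begin{thm}\label{thm:main}{\rm (Existence, uniqueness and continuous dependence)}\\
Let $\sigma\ge0$, let $\mu$ be any finite measure on $\Omega$, and let $w_0\in B^0$ be divergence-free. There exists $T>0$ such that \eqref{NS}, \eqref{data} has exactly one solution on $[0,T]$ satisfying
\begin{equation}\label{class}
 \|\nabla u(t)-\nabla u^{\Os}(t)\|_{L^2(\Omega(t))}\le\eta_1(t)+t^{-1/2}\eta_2(t)\qquad\text{for a.e. }t\in(0,T),
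\end{equation}
for some $\eta_1\in L^2(0,T)$ and some bounded function $\eta_2$ that tends to zero as $t\to0$.

If $\|\mu_k-\mu\|\to0$ and $w_{0,k}\to w_0$ in $B^0$, the corresponding solutions exist on $[0,T]$ for large $k$. Moreover $b_k\to b$ in $\cB_T$ and $U_k\to U$ in $C([0,T];B^{-1/4})$.
\end{thm}

\begin{rem}
Condition \eqref{class} requires no rate of convergence. If $\mu$ has no atoms, it holds as soon as the viscous dissipation is finite, or as soon as $t^{1/2}\|\nabla u(t)\|_{L^2}$ is bounded and tends to zero. The theorem appears to be new already when $\mu$ is a small Dirac mass, or a general function in $L^1(\Omega)$.
\end{rem}

The next statement shows that the singularity of the data affects the interior and the surface differently.

\begin{prop}\label{prop:add}{\rm (Regularity of the surface and of the velocity)}\\
For the solution of Theorem~\ref{thm:main}, the curve $\Gamma(t)$ is of class $C^1$ and depends continuously on $t\in[0,T]$ in the $C^1$ topology. If $\sigma>0$, its curvature belongs to $L^1(0,T;L^\infty)$. One has $\|u(t)\|_{L^2(\Omega(t))}^2\lesssim1+|\log t|$ and
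\[
 \int_0^T\|\nabla u(t)\|_{L^\infty(\Gamma(t))}\dd t<\infty .
\]
On the other hand, $\int_0^T\|\nabla u(t)\|_{L^\infty(\Omega(t))}\dd t=\infty$ whenever $\mu$ has an atom.
\end{prop}

\subsection{Sketch of the proof of the main result}

We write $u=v+w$, where $v$ solves the Navier--Stokes equations in the whole plane. The initial vorticity of $v$ is $\mu-\mu^*$, where $\mu^*$ is the mirror image of $\mu$ across $\Gamma$. The flow $v$ carries all the singularities. The correction $w$ is sought in $L^1B^2\subset L^1\mathrm{Lip}$, and it is driven by the stress of $v$ on the surface.

The main point is that this stress is integrable in time. Consider a piece of vorticity at distance $d$ from $\Gamma$. For $t\ll d^2$ it has not reached the surface. For $t\gg d^2$ it is almost cancelled by its image. This cancellation survives the nonlinear evolution, at any Reynolds number, because the fundamental solution of the vorticity equation is H\"older continuous in the source point. The contribution of the piece to the stress is therefore $t^{-1}\min(d/\sqrt t,\sqrt t/d)^\beta$ times its mass, for some $\beta>0$. The time integral of this function {\em does not depend on $d$}, so the total variation of $\mu$ is all that is needed.

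The resulting bound is critical, and it can only be used within a maximal regularity theory in $L^1$ with respect to time. We prove such a result for a bounded domain with surface tension. The argument rests on the method of Da Prato and Grisvard \cite{DPG}, in the form given to it for inhomogeneous boundary conditions in \cite{SW}.

It remains to deal with the terms $v\cdot\nabla w+w\cdot\nabla v$, which are not small near large atoms. We localize near each atom and use the stability of the Lamb--Oseen vortex in $\R^2$ \cite{GW,GG}, treating the boundary as an off-diagonal perturbation. For a no-slip wall this device is due to Dalibard and Gallay \cite{DG}. To sum over the atoms we use that the operators attached to distinct atoms have a small product, as in \cite{TWW}.

\subsection{Perspectives}

Our result is local in time. The lifespan depends on $\mu$ and not only on $\|\mu\|$, and we do not follow its dependence on the viscosity. In particular we say nothing about the inviscid limit towards the models of \cite{Su,Wan}. We do not know whether \eqref{class} can be dropped. Unbounded fluid domains and two-phase flows are not considered.

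\subsection{Outline of the paper}

Section~\ref{sec2} contains the linear theory of the Stokes system. In Section~\ref{sec3} we introduce the flow $v$ and estimate it near the surface. Section~\ref{sec4} is devoted to the linearization at $v$. Theorem~\ref{thm:main} is proved in Section~\ref{sec5}, and Proposition~\ref{prop:add} in Section~\ref{sec6}. Implicit constants may depend on $\Omega$, $\sigma$ and the data, but never on $t$ or $T$.

\section{The Stokes system with a free boundary}\label{sec2}

We need two levels of regularity: $s=0$ for existence and $s=-\frac14$ for uniqueness. From now on
\[
 s\in\{0,-\tfrac14\},\qquad \vartheta=\tfrac14+\tfrac s2,\qquad \delta=\tfrac18 .
\]

\subsection{Spaces of solutions and data}

For $h\in L^1L^2(\Gamma)$ and $\epsilon>0$, let
\[
 [h]_\epsilon=\inf\bigl\{\|h-h_1\|_{L^1L^2(\Gamma)}+\epsilon\|\partial_th_1\|_{L^1L^2(\Gamma)}\,;\,h_1\in\Wz L^2(\Gamma)\bigr\}.
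\]
The space $\cH^s$ of boundary stresses is defined by the norm
\[
 \|h\|_{\cH^s}=\|h\|_{L^1B^{1/2+s}(\Gamma)}+|h|_\vartheta,\qquad |h|_\vartheta=\int_0^\infty\epsilon^{-1-\vartheta}[h]_\epsilon\dd\epsilon .
\]
Taking $h_1=0$ or $h_1=\min(1,t/\epsilon)h$, we find
\begin{equation}\label{theta}
 |h|_\vartheta\lesssim\|h\|_{L^1L^2(\Gamma)}^{1-\vartheta}\bigl(\|h(0)\|_{L^2(\Gamma)}+\|\partial_th\|_{L^1L^2(\Gamma)}\bigr)^\vartheta .
\end{equation}
In particular,
\begin{equation}\label{Hsmall}
 \|h\|_{\cH^s}\lesssim T^{1-\vartheta}\bigl(\|h(0)\|_{B^{1/2+s}(\Gamma)}+\|\partial_th\|_{L^1B^{1/2+s}(\Gamma)}\bigr).
\end{equation}
Let $\cM$ be the algebra $W^{1,1}B^{1/2}(\Gamma)$, with norm $\|a(0)\|_{B^{1/2}(\Gamma)}+\|\partial_ta\|_{L^1B^{1/2}(\Gamma)}$. Its elements are multipliers of $L^1L^2(\Gamma)$, of $\Wz L^2(\Gamma)$ and of $L^1B^{1/2+s}(\Gamma)$. Hence
\begin{equation}\label{mult}
 \|ah\|_{\cH^s}\lesssim\|a\|_\cM\|h\|_{\cH^s}.
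\end{equation}

Velocities will lie in $E^s=W^{1,1}B^s\cap L^1B^{2+s}$, on which we use the norm
\[
 \|W\|_{E^s}=\|\partial_tW\|_{L^1B^s}+\|W\|_{L^1B^{2+s}}+\|W\|_{L^2B^{1+s}}+\|t^{-1/2}W\|_{L^1B^{1+s}}+\|\nabla W\|_{\cH^s}.
\]
Rotation angles of the surface will lie in $\Theta^s=\Wz B^{1/2+s}(\Gamma)\cap L^1B^{3/2+s}(\Gamma)$.

\begin{lem}\label{lem:emb}
For $W\in E^s$ and $s<r\le s+2$,
\begin{equation}\label{hardy}
 \|W\|_{E^s}+\int_0^Tt^{\frac{r-s}2-1}\|W\|_{B^r}\dd t\lesssim\|W(0)\|_{B^s}+\|\partial_tW\|_{L^1B^s}+\|W\|_{L^1B^{2+s}} .
\end{equation}
For fixed $W$, the norm $\|W\|_{E^s}$ taken on $(0,T)$ tends to zero with $T$. Moreover $\|\theta'\|_{\cH^s}\lesssim\|\theta\|_{\Theta^s}$.
\end{lem}

\begin{proof}
Extend $W$ to $\R^2$ and let $W_j$ be its Littlewood--Paley blocks. Then
\[
 \|W_j\|_{L^\infty L^2}+\|\partial_tW_j\|_{L^1L^2}+4^j\|W_j\|_{L^1L^2}\le c_j2^{-js},
\]
where $\sum c_j$ is controlled by the right-hand side of \eqref{hardy}. For $\varphi\ge0$ and $0\le a<1$ we have $\int t^{-a}\varphi\lesssim\|\varphi\|_\infty^a\|\varphi\|_1^{1-a}$ and $\|\varphi\|_2^2\le\|\varphi\|_\infty\|\varphi\|_1$. These inequalities give the interior bounds. Since $\|\nabla W_j\|_{L^2(\Gamma)}\lesssim2^{3j/2}\|W_j\|_{L^2}$, estimate \eqref{theta} gives $|\nabla W_j|_\vartheta\lesssim c_j$. The contribution of each block vanishes as $T\to0$, so the second claim follows by dominated convergence. For the dyadic blocks of $\theta$, \eqref{theta} gives $|\theta_j'|_\vartheta\lesssim2^{-j\vartheta}\|\theta\|_{\Theta^s}$.
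\end{proof}

The linear problem we have to solve is
\begin{equation}\label{lin}
\begin{aligned}
 \partial_tW-\div\bS(W,Q)&=f,&\div W&=\div g&&\text{in }\Omega,\\
 \bS(W,Q)n+\sigma\theta'n&=h,&\partial_t\theta+n\cdot W'&=\ell&&\text{on }\Gamma .
\end{aligned}
\end{equation}
The unknown $(W,Q,\theta)$ belongs to $\cE^s=E^s\times L^1B^{1+s}\times\Theta^s$. The data $(f,g,h,\ell)$, with $g(0)=0$, belong to the space $\cD^s$ defined by the norm
\[
 \|f\|_{L^1B^s}+\|\partial_tg\|_{L^1B^s}+\|\div g\|_{L^1B^{1+s}}+\|h\|_{\cH^s}+\|\ell\|_{L^1B^{1/2+s}(\Gamma)} .
\]
When $\sigma=0$, we omit $\theta$, $\ell$ and the last equation, here and in the rest of the paper.

\begin{prop}\label{prop:stokes}{\rm (Maximal $L^1$ regularity)}\\
If $T$ is small enough, then for all data in $\cD^s$ system \eqref{lin} has a unique solution in $\cE^s$ with $W(0)=0$, and
\[
 \|(W,Q,\theta)\|_{\cE^s}\lesssim\|(f,g,h,\ell)\|_{\cD^s}.
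\]
\end{prop}

\subsection{Resolvent estimates}

Let $\Delta_D$ be the Dirichlet Laplacian. The operator $\mathbb P=I-\nabla\Delta_D^{-1}\div$ is the orthogonal projection of $L^2$ onto the space $\mathcal J$ of divergence-free fields. It is bounded on $H^1$, hence on $H^r$ for $-\frac12<r\le1$ by interpolation and duality.

\begin{lem}\label{lem:res}
Let $|r|<\frac12$, $|\lambda|\ge1$ and $|\arg\lambda|\le3\pi/4$. The problem
\[
 \lambda w-\div\bS(w,q)=f,\qquad\div w=0,\qquad\bS(w,q)n=h
\]
has a unique solution, and
\[
 |\lambda|\|w\|_{H^r}+\|w\|_{H^{2+r}}+\|q\|_{H^{1+r}}\lesssim\|f\|_{H^r}+\|h\|_{H^{1/2+r}(\Gamma)}+|\lambda|^{\frac14+\frac r2}\|h\|_{L^2(\Gamma)} .
\]
\end{lem}

\begin{proof}
By Korn's inequality the weak formulation is coercive on $\mathcal J\cap H^1$, so there is a unique weak solution. The stationary Stokes system with stress boundary condition is elliptic, see for instance \cite{GS}. Thus
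\[
 \|w\|_{H^{2+r}}+\|q\|_{H^{1+r}}\lesssim\|f-\lambda w\|_{H^r}+\|h\|_{H^{1/2+r}(\Gamma)}+\|w\|_{H^r},
\]
and it suffices to bound $|\lambda|\|w\|_{H^r}$.

Assume first that $h=0$. Then $w=(\lambda+S)^{-1}\mathbb Pf$, where $S\ge0$ is self-adjoint in $\mathcal J$ with form domain $\mathcal J\cap H^1$. The map $f\mapsto\lambda w$ is uniformly bounded on $L^2$ and on $H^1$. Since it is symmetric, it is uniformly bounded on $H^r$ for $|r|<\frac12$.

Assume next that $f=0$. Coercivity and the inequality $\|w\|_{L^2(\Gamma)}^2\lesssim\|w\|_{L^2}\|w\|_{H^1}$ give
\[
 |\lambda|^{1/2}\|w\|_{L^2}+\|w\|_{H^1}\lesssim|\lambda|^{-1/4}\|h\|_{L^2(\Gamma)},
\]
which settles the case $r\ge0$. If $r<0$, let $\tilde w$ be the solution with force $\tilde f\in H^{-r}$ and zero stress. Then $\int_\Omega w\cdot\tilde f=\int_\Gamma h\cdot\tilde w$. By the first case and interpolation,
\[
 \|\tilde w\|_{L^2(\Gamma)}\lesssim\|\tilde w\|_{B^{1/2}}\lesssim|\lambda|^{-\frac34+\frac r2}\|\tilde f\|_{H^{-r}},
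\]
and we conclude by duality.
\end{proof}

\subsection{The case without surface tension}

We prove Proposition~\ref{prop:stokes} for $\sigma=0$. Uniqueness follows from the energy identity applied to $\int_0^tW\dd t'\in W^{1,1}H^1$. The field $\nabla\Delta_D^{-1}\div g$ belongs to $E^s$ and vanishes at $t=0$. After subtracting it, we may assume that $g=0$.

It is enough to estimate $W$ in $L^1B^{2+s}$. Indeed, $Q$ solves $\Delta Q=\div f$ in $\Omega$ with $Q=2n\cdot(\nabla W)n-n\cdot h$ on $\Gamma$, which bounds $Q$ in $L^1B^{1+s}$. The equation then bounds $\partial_tW$, and Lemma~\ref{lem:emb} gives the rest.

\medskip\noindent{\bf Step 1:} {\em Data at a single frequency.}\\
Fix $N\ge1$. We consider two holomorphic families of operators $R(\lambda)$, each defined on a normed space of data $y$.
\begin{itemize}
\item[(a)] The datum is $y\in H^{s+\delta}$, with norm $\|y\|_N=N^{-\delta}\|y\|_{H^{s+\delta}}+N^\delta\|y\|_{H^{s-\delta}}$. Then $R(\lambda)y$ is the velocity of Lemma~\ref{lem:res} for $f=y$ and $h=0$.
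\item[(b)] The datum $y$ is a function on $\Gamma$ with Fourier frequencies at most $N$, and $\|y\|_N=N^{1/2+s}\|y\|_{L^2(\Gamma)}$. Then $R(\lambda)y$ is the velocity for $f=0$ and $h=N^2(\lambda+N^2)^{-1}y$.
\end{itemize}
Let $\|y\|_N=1$ and $w=R(\lambda)y$. In both cases Lemma~\ref{lem:res} gives
\[
 |\lambda|\|w\|_{H^r}+\|w\|_{H^{2+r}}\lesssim N^{r-s},\qquad r=s\pm\delta .
\]
By interpolation,
\[
 \|w\|_{B^{2+s}}\lesssim\min\bigl(1,(N^2/|\lambda|)^{\delta/2}\bigr),\qquad |\lambda|\|w\|_{B^s}\lesssim(|\lambda|/N^2)^{\delta/2}.
\]
Now $\partial_\lambda w$ is the velocity produced by the force $-w$, to which we must add $-(\lambda+N^2)^{-1}w$ in case (b). Lemma~\ref{lem:res} with $h=0$ also holds in $B^s$, by interpolation. Therefore
\[
 |\lambda|\,\|\partial_\lambda w\|_{B^{2+s}}\lesssim(|\lambda|/N^2)^{\delta/2}.
\]
For $0<t\le1$ let $\Phi(t)=\frac1{2\pi i}\int e^{\lambda t}R(\lambda)\dd\lambda$. The contour consists of the arc $|\lambda|=1/t$, $|\arg\lambda|\le3\pi/4$, and of the two rays $\arg\lambda=\pm3\pi/4$ issuing from its ends. Estimating this integral directly, and also after one integration by parts, we get
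\begin{equation}\label{kernel}
 \|\Phi(t)y\|_{B^{2+s}}\lesssim t^{-1}\min\bigl(N^2t,(N^2t)^{-1}\bigr)^{\delta/2}\|y\|_N .
\end{equation}
The right-hand side is integrable in $t$, uniformly in $N$.

Let $y(t)$ be smooth and vanish near $t=0$. By Laplace inversion, $W=\Phi*y$ solves \eqref{lin} with $f=y$ in case (a), and with $h=N^2(\partial_t+N^2)^{-1}y$ in case (b). Thus $\|W\|_{E^s}+\|Q\|_{L^1B^{1+s}}\lesssim\int_0^T\|y\|_N\dd t$, and this extends to all integrable $y$ by density. Taking $N=1$ in \eqref{kernel}, we also see that the velocity produced by a force alone satisfies
\begin{equation}\label{gain}
 \|W\|_{L^1B^{2+s}}\lesssim T^{\delta/2}\|f\|_{L^1H^{s+\delta}} .
\end{equation}

\medskip\noindent{\bf Step 2:} {\em Decomposition of the data.}\\
The Littlewood--Paley decomposition of an extension of $f$ gives $f=\sum_{j\ge0}f_j$, with $\sum_j\int_0^T\|f_j\|_{2^j}\dd t\lesssim\|f\|_{L^1B^s}$.

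To decompose $h$, let $\Pi_j$ be the projection on the frequencies at most $2^j$. Let $r_j=4^j(\partial_t+4^j)^{-1}$, with zero initial condition. This operator is a contraction of $L^1L^2(\Gamma)$. It satisfies $\partial_tr_j=4^j(1-r_j)$ and $\|(1-r_j)h\|_{L^1L^2(\Gamma)}\le2[h]_{4^{-j}}$. Since $2\vartheta=\frac12+s>0$, it follows that
\begin{equation}\label{hdec}
 \sum_{j\ge0}2^{j(1/2+s)}\Bigl(\|(1-\Pi_j)h\|_{L^1L^2(\Gamma)}+\|(1-r_j)h\|_{L^1L^2(\Gamma)}\Bigr)\lesssim\|h\|_{\cH^s}.
\end{equation}
Set $h_0=\Pi_0r_0h$ and $h_j=(\Pi_jr_j-\Pi_{j-1}r_{j-1})h$ for $j\ge1$. Then $h=\sum h_j$ and $h_j=r_jy_j$, where $y_0=\Pi_0h$ and
\[
 y_j=h_j+\Pi_j(1-r_j)h-\tfrac14\Pi_{j-1}(1-r_{j-1})h,\qquad j\ge1 .
\]
By \eqref{hdec} we have $\sum_j\int_0^T\|y_j\|_{2^j}\dd t\lesssim\|h\|_{\cH^s}$. Summing the solutions given by Step~1 proves the proposition for $\sigma=0$.

\subsection{The effect of surface tension}

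Let $\sigma>0$. For $\theta\in\Theta^s$, denote by $W[\theta]$ the solution of the previous problem with $f=g=0$ and $h=-\sigma\theta'n$. It is well defined by Lemma~\ref{lem:emb}. Let $\langle D\rangle=1+|D|$, where $|D|$ is the square root of minus the second arclength derivative on $\Gamma$. We claim that
\begin{equation}\label{cap}
 \Bigl\|n\cdot W[\theta]'-\frac\sigma2\langle D\rangle\theta\Bigr\|_{L^1B^{1/2+s}(\Gamma)}\lesssim T^{\delta/2}\|\theta\|_{\Theta^s}.
\end{equation}

To prove this, let $\psi$ be the harmonic function with boundary value $-\sigma\langle D\rangle^{-1}\theta'$. It belongs to $\Wz B^{1+s}\cap L^1B^{2+s}$. The Dirichlet-to-Neumann map equals $|D|$ up to an operator of order zero \cite[Chapter~7]{Ta}. Hence $\partial_n\psi+\sigma\theta'$ is the image of $\theta$ by an operator of order zero.

Fix $\phi\in C^\infty(\overline\Omega)$ with $\phi=0$ and $\nabla\phi=n$ on $\Gamma$, and set
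\[
 W_1=\tfrac12(\psi\nabla\phi-\phi\nabla\psi),\qquad Q_1=-\nabla\phi\cdot\nabla\psi .
\]
Then $\bS(W_1,Q_1)=\psi\nabla^2\phi-\phi\nabla^2\psi+(\nabla\phi\cdot\nabla\psi)I$. It follows that
\begin{align*}
 \div\bS(W_1,Q_1)&=2\nabla^2\phi\,\nabla\psi+\psi\nabla\Delta\phi,&\div W_1&=\tfrac12\psi\Delta\phi&&\text{in }\Omega,\\
 \bS(W_1,Q_1)n&=(\partial_n\psi)n+\psi\,\nabla^2\phi\,n,&W_1&=\tfrac12\psi n&&\text{on }\Gamma .
\end{align*}
As $\Delta W_1$ involves at most two derivatives of $\psi$, the regularity theory of the Dirichlet problem shows that $W_1\in\Wz B^{1+s}\cap L^1B^{2+s}$. The field $W_2=\nabla\Delta_D^{-1}\div W_1$ belongs to $\Wz B^{2+s}$.

The difference $W[\theta]-W_1+W_2$ is divergence-free. By the formulas above, it solves the Stokes system with a force in $L^1H^{s+\delta}$ and a boundary stress in $\Wz B^{1/2+s}(\Gamma)$. Both are bounded by $C\|\theta\|_{\Theta^s}$ in these spaces. Using \eqref{gain} and \eqref{Hsmall}, we deduce that
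\[
 \|W[\theta]-W_1\|_{L^1B^{2+s}}\lesssim T^{\delta/2}\|\theta\|_{\Theta^s}.
\]
Finally $n\cdot W_1'=\frac12\psi'=\frac\sigma2|D|^2\langle D\rangle^{-1}\theta$. This differs from $\frac\sigma2\langle D\rangle\theta$ by an operator of order zero, and \eqref{cap} follows.

Now let $W_0$ solve the problem with $\sigma=0$ and data $(f,g,h)$. System \eqref{lin} is equivalent to
\[
 W=W_0+W[\theta],\qquad\partial_t\theta+n\cdot W[\theta]'=\ell-n\cdot W_0' .
\]
Working on each dyadic block, one sees that $\partial_t+\frac\sigma2\langle D\rangle$ is an isomorphism from $\Theta^s$ onto $L^1B^{1/2+s}(\Gamma)$, uniformly in $T$. By \eqref{cap}, the equation for $\theta$ is a small perturbation of it when $T$ is small. This completes the proof of Proposition~\ref{prop:stokes}.\qed

\section{An auxiliary flow in the whole plane}\label{sec3}

In this section the constants depend on $\mu$ only through an upper bound on $\|\mu\|$.

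\subsection{The mirror image of the vorticity}

Fix $d_0>0$ such that normal coordinates are valid in $\{d\le2d_0\}$, and fix a point $y_\infty\notin\overline\Omega$. For $y\in\Omega$, let $y^*$ be the reflection of $y$ across $\Gamma$ if $d(y)<d_0$, and let $y^*=y_\infty$ otherwise. The quantities $d(y)$, $d(y^*)$ and $|y-y^*|$ are comparable. We denote push-forward by $y\mapsto y^*$ with a star, and we set
\[
 \bar\mu=\mu-\mu^*,\qquad\nu=|\mu|+|\mu|^* .
\]
Note that $\nu(\Gamma)=0$.

\begin{lem}\label{lem:mirror}
One has $\|\BS[\mu]-K*\bar\mu\|_{H^{1/2}}\lesssim\|\mu\|$.
\end{lem}

\begin{proof}
Let $L_y(x)=\frac1{2\pi}\log(|x-y|/|x-y^*|)$. The function $\cG_\Omega(\cdot,y)-L_y$ is harmonic in $\Omega$ and equals $-L_y$ on $\Gamma$. It is thus enough to show that $L_y$ is bounded in $W^{1,\infty}(\Gamma)$ uniformly in $y$, since its harmonic extension is then bounded in $H^{3/2}$.

This is clear if $d(y)\ge d_0$. Otherwise write $y=x_0-dn_0$ and $y^*=x_0+dn_0$, with $x_0\in\Gamma$ and $n_0=n(x_0)$. For $x\in\Gamma$ let $z=x-x_0$. Both $|x-y|$ and $|x-y^*|$ are comparable to $|z|+d$, and
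\[
 \frac{|x-y|^2}{|x-y^*|^2}=1+\frac{4d\,z\cdot n_0}{|x-y^*|^2}.
\]
Since $|z\cdot n_0|\lesssim|z|^2$ and $|(z\cdot n_0)'|\lesssim|z|$, the right-hand side has a bounded derivative along $\Gamma$.
\end{proof}

Consequently the initial velocity can be written as
\begin{equation}\label{u0dec}
 u_0=K*\bar\mu+\bar w_0,\qquad\bar w_0\in B^0,\quad\div\bar w_0=0 .
\end{equation}

\subsection{Pointwise estimates}

Let $\omega$ be the solution of $\partial_t\omega+v\cdot\nabla\omega=\Delta\omega$, $v=K*\omega$, in $\R^2$ with initial value $\bar\mu$. Let $p_v=(-\Delta)^{-1}\div\div(v\otimes v)$ be the pressure. We use the following known results, for which we refer to Theorems~1.1 and~1.2 and Sections~2.1 and~3 of \cite{GG}.

The solution exists and is unique among those bounded in $L^1(\R^2)$. For $t>0$ it depends continuously on the initial measure in total variation. It is represented as $\omega(t,x)=\int\cG_v(t,x,y)\dd\bar\mu(y)$, where the fundamental solution satisfies
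\begin{equation}\label{osada}
 0<\cG_v(t,x,y)\lesssim\frac1t\,e^{-\frac{|x-y|^2}{8t}},\qquad
 |\cG_v(t,x,y)-\cG_v(t,x,\tilde y)|\lesssim\frac1t\Bigl(\frac{|y-\tilde y|}{\sqrt t}\Bigr)^{2\beta}.
\end{equation}
The exponent $\beta\in(0,\frac12)$ and the constants depend only on a bound for $\|\bar\mu\|$. These estimates are due to Osada \cite{Os} and to Carlen and Loss \cite{CL}; we have written the second one in scale invariant form.

By parabolic smoothing and scaling,
\begin{equation}\label{vq}
 \|\partial_t^j\nabla^k\omega\|_{L^q}\lesssim t^{\frac1q-1-j-\frac k2},\qquad
 \|\partial_t^j\nabla^kv\|_{L^q}\lesssim t^{\frac1q-\frac12-j-\frac k2}.
\end{equation}
The first bound holds for all $q\in[1,\infty]$. The second holds if $q>2$, or if $q>1$ and $k\ge1$.

We now exploit the cancellation between $\mu$ and $\mu^*$. Define
\begin{gather*}
 \dd\nu_t=\min\bigl(1,d/\sqrt t\bigr)^\beta\dd\nu,\qquad M(t,x)=\int\frac{\dd\nu_t(y)}{|x-y|+\sqrt t},\\
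 m(t)=\int\min\Bigl(\frac{d(y)}{\sqrt t},\frac{\sqrt t}{d(y)}\Bigr)^\beta\dd\nu(y).
\end{gather*}
The functions $M$ and $m$ change by at most a bounded factor when $t$ is doubled or when $x$ is moved by $\sqrt t$. By Fubini's theorem,
\begin{equation}\label{dini}
 \int_0^\infty m(t)\frac{\dd t}t=\frac4\beta\|\nu\|,\qquad\text{hence}\qquad e(T):=\int_0^Tm(t)\frac{\dd t}t\xrightarrow[T\to0]{}0 .
\end{equation}
Also $m(t)\lesssim e(T)$ for $t\le T$. Since $\Gamma$ is a smooth curve, the norm of $(|\cdot-y|+\sqrt t)^{-1}$ in $L^2(\Gamma)$ is at most $C(d(y)+\sqrt t)^{-1/2}$. Minkowski's inequality then gives
\begin{equation}\label{MGamma}
 \|M(t)\|_{L^2(\Gamma)}\lesssim t^{-1/4}m(t).
\end{equation}

\begin{prop}\label{prop:point}
For all $j,k\ge0$, all $t>0$ and all $x\in\R^2$,
\[
 |\partial_t^j\nabla^kv|+\sqrt t\,|\partial_t^j\nabla^kp_v|\lesssim t^{-j-k/2}M(t,x).
\]
\end{prop}

\begin{proof}
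We have $\omega(t,x)=\int_\Omega\bigl(\cG_v(t,x,y)-\cG_v(t,x,y^*)\bigr)\dd\mu(y)$. When $d(y)<\sqrt t$ we bound the integrand by the geometric mean of the two estimates in \eqref{osada}; otherwise we use the first one. This gives $|\omega(t)|\lesssim G_{4t}*\nu_t$.

In view of \eqref{vq}, interior estimates for the vorticity equation on the cylinder $(t/2,t]\times B(x,\sqrt t)$ yield
\[
 |\partial_t^j\nabla^k\omega|\lesssim t^{-j-k/2}\,G_{8t}*\nu_t .
\]
Since $|K|*G_{8t}\lesssim(|x|+\sqrt t)^{-1}$, the bound on $v$ follows.

The function $\partial_t^j\nabla^kp_v$ is obtained from $\Psi=\partial_t^j\nabla^k(v\otimes v)$ by a Calder\'on--Zygmund operator, and $|\Psi|+\sqrt t|\nabla\Psi|\lesssim t^{-j-k/2}M^2$. Splitting the singular integral at distance $\sqrt t$, we obtain
\[
 t^{j+k/2}|\partial_t^j\nabla^kp_v(t,x)|\lesssim\int_{\R^2}\frac{M(t,y)^2}{(|x-y|+\sqrt t)^2}\dd y .
\]
By the Cauchy--Schwarz inequality, $M(t,y)^2\lesssim\int(|y-z|+\sqrt t)^{-2}\dd\nu_t(z)$. Hence the last integral is bounded by a multiple of
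\[
 \int\frac{\log(2+|x-z|/\sqrt t)}{(|x-z|+\sqrt t)^2}\dd\nu_t(z)\lesssim\frac{M(t,x)}{\sqrt t}.\qedhere
\]
\end{proof}

\subsection{Composition with the moving coordinates}

For $b_1,b_2\in\cB_T$, the associated maps satisfy
\begin{equation}\label{Xdiff}
 \|\nabla X_1-\nabla X_2\|_{L^\infty B^1}+\|\nabla X_1-\nabla X_2\|_\cM+\|t^{-1/2}(X_1-X_2)\|_{L^\infty B^1}\lesssim\|b_1-b_2\|_{\cB_T}.
\end{equation}
We fix $\rho_0>0$, depending only on $\Omega$, so small that the following holds in the ball $\|b\|_{\cB_T}\le\rho_0$.
\begin{itemize}
\item Each $X(t)$ is a $C^1$ diffeomorphism, uniformly bi-Lipschitz, and $|X(t,x)-x|\le\sqrt t$.
\item The matrices $A$, $Z$, $Z^{-1}$ are Lipschitz functions of $b$ with values in $L^\infty B^1$ and in $\cM$, and $|X'|^{-1}$ is a Lipschitz function of $b$ with values in $\cM$.
\end{itemize}
The second point follows by expanding these quantities in power series of $\nabla X-I$ in the two algebras. From now on $b,b_1,b_2$ lie in this ball.

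\begin{lem}\label{lem:int}
One has $\|v\circ X\|_{B^1}+\|(\nabla v)\circ X\|_{B^0}\lesssim t^{-1/2}$ and
\[
 \|v\circ X_1-v\circ X_2\|_{B^1}+\|(\nabla v)\circ X_1-(\nabla v)\circ X_2\|_{B^0}\lesssim t^{-1/2}\|b_1-b_2\|_{\cB_T}.
\]
Moreover $v\circ X\in E^{-1/4}$, with initial value $K*\bar\mu$, and $p_v\circ X\in L^1B^{3/4}$.
\end{lem}

\begin{proof}
Composition with $X$ is bounded on $L^q$ and $W^{1,q}$. So \eqref{GN} and \eqref{vq} give $\|(\nabla^kv)\circ X\|_{B^0}\lesssim t^{-k/2}$ for $k\ge1$. By the chain rule and \eqref{prod}, we then have $\|(\nabla^kv)\circ X\|_{B^1}\lesssim t^{-(k+1)/2}$ for $k\ge0$, and $\|v\circ X\|_{B^2}\lesssim t^{-1}$. For the differences we use \eqref{Xdiff} and the formula
\begin{equation}\label{taylor}
 \Psi\circ X_1-\Psi\circ X_2=\int_0^1(\nabla\Psi)\bigl(aX_1+(1-a)X_2\bigr)\dd a\ (X_1-X_2).
\end{equation}

By interpolation, $\|v\circ X\|_{B^{7/4}}\lesssim t^{-7/8}$. Take $q=7/4$, so that $L^q\subset B^{-1/4}$ and $W^{1,q}\subset B^{3/4}$. From \eqref{vq} and the Navier--Stokes equations,
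\[
 \|\partial_tv\|_{L^q}+\|\nabla p_v\|_{L^q}\lesssim t^{-13/14},\qquad\|p_v\|_{L^2}\lesssim t^{-1/2},\qquad\|\nabla v\|_{L^q}\lesssim t^{-3/7}.
\]
Since $b\in L^2L^\infty$, this shows that $\partial_t(v\circ X)\in L^1B^{-1/4}$ and $p_v\circ X\in L^1B^{3/4}$. Finally, as $t\to0$ we have $|v\circ X-v|\lesssim t^{-1/2}|X-x|\,M=o(1)M$, and $M(t)$ is bounded in $L^q(\Omega)$. This identifies the initial value.
\end{proof}

The following estimate is the key to the whole argument.

\begin{lem}\label{lem:bdry}
The maps
\[
 b\mapsto\bS(v,p_v)\circ X\in\cH^0,\qquad b\mapsto v\circ X\in L^1B^{3/2}(\Gamma)\cap L^2B^{1/2}(\Gamma)
\]
are bounded by $Ce(T)$, and they are Lipschitz with constant $Ce(T)$.
\end{lem}

\begin{proof}
Let $\Psi$ be one of the functions $\bS(v,p_v)$, $\nabla v$, $v/\sqrt t$. Let $h$ be the restriction of $\Psi\circ X$ to $\Gamma$. Since $|X-x|\le\sqrt t$, Proposition~\ref{prop:point} and \eqref{MGamma} give
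\begin{equation}\label{hb1}
 \|h\|_{L^2(\Gamma)}\lesssim\frac{m(t)}{t^{3/4}},\qquad\|h\|_{B^{1/2}(\Gamma)}\lesssim\frac{m(t)}t,\qquad
 \|\partial_th\|_{L^2(\Gamma)}\lesssim\frac{m(t)}{t^{3/4}}\Bigl(\frac1t+\frac{a(t)}{\sqrt t}\Bigr).
\end{equation}
Here $a=\|b\|_{L^\infty(\Omega)}$ is bounded in $L^2(0,T)$. The middle bound comes from interpolation between $L^2(\Gamma)$ and $H^1(\Gamma)$, and it shows that $\|h\|_{L^1B^{1/2}(\Gamma)}\lesssim e(T)$.

Next, use a smooth dyadic partition of unity in time to write $h=\sum h_l$, where $h_l$ is supported in $t\approx t_l=2^{-l}T$. Then
\[
 \|h_l\|_{L^1L^2(\Gamma)}\lesssim t_l^{1/4}m(t_l),\qquad\|\partial_th_l\|_{L^1L^2(\Gamma)}\lesssim t_l^{-3/4}m(t_l).
\]
By \eqref{theta} we get $|h_l|_{1/4}\lesssim m(t_l)$. Summing over $l$ gives $\|h\|_{\cH^0}\lesssim e(T)$.

The same argument applies to $h=(\Psi\circ X_1-\Psi\circ X_2)/\|b_1-b_2\|_{\cB_T}$. Indeed, $\sqrt t\,\nabla\Psi$ obeys the same pointwise bounds as $\Psi$. So \eqref{taylor} and \eqref{Xdiff} show that $h$ satisfies \eqref{hb1}, with
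\[
 a=\|b_1\|_{L^\infty}+\|b_2\|_{L^\infty}+\|b_1-b_2\|_{L^\infty}/\|b_1-b_2\|_{\cB_T}.
\]

This proves the claim for the stress. For the velocity, the choice $\Psi=v/\sqrt t$ gives $\|v\circ X\|_{B^{1/2}(\Gamma)}\lesssim m(t)/\sqrt t$, whose norm in $L^2(0,T)$ is at most $Ce(T)$. The choice $\Psi=\nabla v$ and the identity $(v\circ X)'=((\nabla v)\circ X)X'$ give the bound in $L^1B^{3/2}(\Gamma)$. Differences are treated in the same way.
\end{proof}

\subsection{Behavior for short times}

The next lemma is essentially contained in \cite{GG}. We include a proof by rescaling, of the kind used in \cite{TWW}, because we need to let the data vary. Let $\omega^{\Os}(t)$ be the convolution of $G_t$ with the atomic part of $\bar\mu$.

\begin{lem}\label{lem:short}
Let $\|\mu_k-\mu\|\to0$ and $t_k\to0$, and let $\omega_k$ be the vorticity associated with $\bar\mu_k$. Then $t_k\|\omega_k(t_k)-\omega^{\Os}(t_k)\|_{L^\infty}\to0$. In particular,
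\begin{equation}\label{vOs}
 \sqrt t\,\|v-u^{\Os}\|_{B^1}+\sqrt t\,\|\nabla(v-u^{\Os})\|_{L^2(X(t,\Omega))}\xrightarrow[t\to0]{}0 .
\end{equation}
\end{lem}

\begin{proof}
Take any points $y_k\in\R^2$ and set $\tilde\omega_k(t,x)=t_k\omega_k(t_kt,y_k+\sqrt{t_k}\,x)$. After extraction, $y_k$ converges to some point $\bar y$ or to infinity. For each $R$, the total variation of $\bar\mu_k$ on $B(y_k,R\sqrt{t_k})\setminus\{\bar y\}$ tends to zero. So, along a subsequence, the initial values of $\tilde\omega_k$ converge vaguely to some $\alpha\delta_z$, where $\alpha=\bar\mu(\{\bar y\})$ or $\alpha=0$.

By \eqref{vq} we may assume that $\tilde\omega_k$ converges locally smoothly for $t>0$ to a limit $\tilde\omega$, which is bounded in $L^1$. The velocities converge to $K*\tilde\omega$, because the vorticity at distance larger than $R$ contributes $O(1/R)$. For a test function $\varphi$, the equation gives $|\frac{\rm d}{{\rm d}t}\int\tilde\omega_k\varphi|\lesssim_\varphi1+t^{-1/2}$. Hence $\tilde\omega$ solves the vorticity equation with initial value $\alpha\delta_z$, and by uniqueness $\tilde\omega=\alpha G_t(\cdot-z)$. The rescalings of $\omega^{\Os}$ have the same limit. Evaluating at $(t,x)=(1,0)$ proves the first claim.

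Now take $\mu_k=\mu$. Interpolating with the $L^1$ bound, we get $\|\omega-\omega^{\Os}\|_{L^q}=o(t^{1/q-1})$ for $q>1$. By \eqref{GN} and \eqref{vq}, this gives \eqref{vOs} with $K*\omega^{\Os}$ in place of $u^{\Os}$.

The difference $K*\omega^{\Os}-u^{\Os}$ is a sum of Lamb--Oseen vortices centered outside $\overline\Omega$. The contribution of each of them to \eqref{vOs} tends to zero, and it is bounded by a constant times its circulation. We conclude by dominated convergence.
\end{proof}

\section{The linearized evolution at the auxiliary flow}\label{sec4}

For a time-dependent vector field $V$ we set
\[
 \cA_VW=V\cdot\nabla W+W\cdot\nabla V,\qquad\|V\|_*=\sup_{0<t<T}\sqrt t\,\|V(t)\|_{B^1}.
\]
Let $F=L^1B^s$. By \eqref{prod},
\begin{equation}\label{AV}
 \|\cA_VW\|_F\lesssim\|V\|_*\,\|t^{-1/2}W\|_{L^1B^{1+s}} .
\end{equation}

\begin{prop}\label{prop:lin}
Proposition~\ref{prop:stokes} remains true if the term $\cA_vW$ is added to the left-hand side of the first equation in \eqref{lin}. The time $T$ and the constant in the estimate now depend on $\mu$, but the constant is still independent of $T$.
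\end{prop}

Let $\cR f$ be the velocity given by Proposition~\ref{prop:stokes} for the data $(f,0,0,0)$, and let $\cK_V=\cA_V\cR$. This operator is bounded on $F$, with norm at most $C\|V\|_*$. If $W_0$ solves \eqref{lin}, the modified problem is equivalent to
\[
 W=W_0-\cR\varphi,\qquad(I+\cK_v)\varphi=\cA_vW_0 .
\]
So we must invert $I+\cK_v$ on $F$, uniformly for small $T$. We write $\cK_i=\cK_{V_i}$ and note that $\|V_i\|_*\lesssim|\alpha_i|$ by \eqref{GN}. We shall use the quantity
\[
 \cN(W)=\int_0^T\bigl(t^{-1/2}\|W\|_{B^{1+s}}+t^{-3/4}\|W\|_{L^2}\bigr)\dd t .
\]
By \eqref{hardy} with $r=1+s$ and $r=\frac12+s$, we have $\cN(\cR f)\lesssim\|f\|_F$. The proof has four steps.

\medskip\noindent{\bf Step 1:} {\em Sources located away from a vortex.}

\begin{lem}\label{lem:loc}
Let $D\subset\Omega$ be a disk centered at $x_i$. Let $W$ be divergence-free, and assume that $\curl W$, extended by zero for $t<0$, solves the heat equation in $(-\infty,T)\times D$. Then $\|\cA_{V_i}W\|_F\lesssim T^{1/4}\cN(W)$, with a constant depending on $D$.
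\end{lem}

\begin{proof}
Let $D'$ be a smaller concentric disk. We use interior estimates for the heat equation, and then for the equation $\Delta W=\nabla^\perp\curl W$. They give
\[
 \|W(t)\|_{C^2(D')}\lesssim\|W(t)\|_{L^2}+\int_0^t\|W(t')\|_{L^2}\dd t' .
\]
Take $\chi\in C_c^\infty(D')$ equal to $1$ near $x_i$. Then $\|\cA_{\chi V_i}W\|_{B^s}\lesssim t^{-1/2}\|W\|_{C^2(D')}$, and the time integral of this quantity is at most $CT^{1/4}\cN(W)$. For the remaining part we use \eqref{AV} and the bound $\|(1-\chi)V_i\|_*\lesssim T^{1/2}$.
\end{proof}

\medskip\noindent{\bf Step 2:} {\em Sources located in the core of a vortex.}

\begin{lem}\label{lem:core}
Let $R\ge1$, and let $f(t)$ be supported in $B(x_i,2R\sqrt t)$. There is a divergence-free field $W$ on $\R^2$ such that $\zeta=\curl W$ vanishes for $t<0$, solves
\[
 \partial_t\zeta-\Delta\zeta=\curl(f-\cA_{V_i}W)\quad\text{in }(-\infty,T)\times\R^2,
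\]
and
\[
 \cN(W)\le C_R\int_0^Tt^{-s/2}\|f(t)\|_{L^2}\dd t .
\]
\end{lem}

\begin{proof}
By Duhamel's formula it suffices to solve the homogeneous equation for $t>t_0$ with $\zeta(t_0)=\curl f(t_0)$, and to show that $\cN(W)\lesssim t_0^{-s/2}\|f(t_0)\|_{L^2}$.

In the variables $\xi=(x-x_i)/\sqrt t$ and $\tau=\log(t/t_0)$, write $\zeta=t^{-1}\hat\zeta$ and $W=t^{-1/2}\hat W$, with $\hat W=K*\hat\zeta$. Then $\partial_\tau\hat\zeta=(\cL-\alpha_i\Lambda)\hat\zeta$, where
\[
 \cL=\Delta+\tfrac12\xi\cdot\nabla+1,\qquad\Lambda\hat\zeta=(K*G_1)\cdot\nabla\hat\zeta+(K*\hat\zeta)\cdot\nabla G_1 .
\]
Let $Y$ be the space of functions with zero integral in $L^2(\R^2,e^{|\xi|^2/4}\dd\xi)$. Let $Y^1$ be the subspace of those whose gradient is square integrable for the same weight, and let $Y^{-1}$ be its dual. By \cite[Section~4]{GW}, the operator $\cL$ is self-adjoint in $Y$ with $\cL\le-\frac12$ and form domain $Y^1$, and $\Lambda$ is skew-symmetric. Moreover $\Lambda$ is bounded from $Y^1$ to $Y$.

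The form of $-\cL+\alpha_i\Lambda$ is thus bounded and coercive on $Y^1$. The associated semigroup is analytic, and its norm in $Y$ is at most $e^{-\tau/2}$. Because of the support condition, $\|\hat\zeta(0)\|_{Y^{-1}}\le C_R\|f(t_0)\|_{L^2}$. With $\tau_*=\min(\tau,1)$, we obtain
\[
 \tau_*^{1/2}\|\hat\zeta(\tau)\|_Y+\tau_*\|\hat\zeta(\tau)\|_{Y^1}\lesssim e^{-\tau/2}\|f(t_0)\|_{L^2}.
\]
Since $\hat\zeta$ has zero integral and a finite first moment, the Fourier transform of $\hat W$ is bounded near the origin. Hence $\|\hat W\|_{H^1(\R^2)}\lesssim\|\hat\zeta\|_Y$ and $\|\hat W\|_{H^2(\R^2)}\lesssim\|\hat\zeta\|_{Y^1}$.

Returning to the original variables, we find $\|W\|_{L^2}\le\|\hat W\|_{L^2(\R^2)}$ and $\|W\|_{B^{1+s}}\lesssim t^{-(1+s)/2}\|\hat W\|_{H^{3/2}(\R^2)}$. Therefore
\[
 \cN(W)\lesssim\int_{t_0}^Tt^{-1-s/2}\|\hat W\|_{H^{3/2}}\dd t\lesssim t_0^{-s/2}\|f(t_0)\|_{L^2}\int_0^\infty\tau_*^{-3/4}e^{-(1+s)\tau/2}\dd\tau .
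\]
The last integral is finite.
\end{proof}

\medskip\noindent{\bf Step 3:} {\em Inversion for one vortex.}\\
Let $\chi$ be smooth, equal to $1$ on $B(0,1)$ and supported in $B(0,2)$. Split $V_i=V^{\rm in}+V^{\rm out}$, where $V^{\rm in}=\chi\bigl((x-x_i)/(R\sqrt t)\bigr)V_i$. We have
\[
 |\nabla^kV^{\rm out}|\lesssim|\alpha_i|\,(|x-x_i|+R\sqrt t)^{-1-k}.
\]
So \eqref{GN} gives $\|V^{\rm out}\|_*\lesssim|\alpha_i|/R$ as long as $R\sqrt T\le1$. We fix $R$ such that $\|\cK_{V^{\rm out}}\|\le\frac12$, and we assume that $2R\sqrt T<d(x_i)$.

Given $\varphi\in F$, let $\varphi_1=(I+\cK_{V^{\rm out}})^{-1}\varphi$ and $f=-\cK_{V^{\rm in}}\varphi_1$. Then $(I+\cK_i)\varphi_1=\varphi-f$. The force $f$ is supported in $B(x_i,2R\sqrt t)$, and
\[
 \|f\|_{L^2}\le\|V^{\rm in}\|_{L^\infty}\|\nabla\cR\varphi_1\|_{L^2}+\|\nabla V^{\rm in}\|_{L^2}\|\cR\varphi_1\|_{L^\infty}\lesssim t^{-1/2}\|\cR\varphi_1\|_{B^1}.
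\]
By \eqref{hardy} with $r=1$, we get $\int_0^Tt^{-s/2}\|f\|_{L^2}\dd t\lesssim\|\varphi\|_F$.

Let $W$ be given by Lemma~\ref{lem:core}, and set $\varphi_2=f-\cA_{V_i}W$. By \eqref{AV} we have $\|\varphi_2\|_F\lesssim\|\varphi\|_F$. Moreover
\[
 (I+\cK_i)(\varphi_1+\varphi_2)=\varphi+\cA_{V_i}(\cR\varphi_2-W).
\]
The vorticities of $\cR\varphi_2$ and of $W$ both solve the heat equation in $\Omega$ with source $\curl\varphi_2$ and zero initial value. By Lemma~\ref{lem:loc}, the last term is therefore at most $CT^{1/4}\|\varphi\|_F$. For small $T$, it follows that $I+\cK_i$ has a right inverse, bounded independently of $T$.

The construction is uniform when $\alpha_i$ is replaced by $a\alpha_i$ with $0\le a\le1$. So the operators $I+a\cK_i$ form a continuous path of surjections starting at the identity. Invertibility is both an open and a closed condition among surjections, so all of them are invertible. We have thus found $T_i>0$ and $C_i\ge1$ such that
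\[
 \|(I+\cK_i)^{-1}\|\le C_i\qquad\text{for }T\le T_i .
\]

\medskip\noindent{\bf Step 4:} {\em End of the proof of Proposition~\ref{prop:lin}.}\\
Since $\|\cK_i\|\lesssim|\alpha_i|$, the Neumann series allows us to take $C_i\le1+C|\alpha_i|$ for all but finitely many $i$. Hence $C_*=\prod_iC_i$ is finite. By \eqref{vOs} there is an integer $J$ such that
\[
 \Bigl\|\cK_v-\sum_{i\le J}\cK_i\Bigr\|\le\frac1{4C_*}\qquad\text{for small }T .
\]

Let $i\ne j$. Choose a cut-off function $\chi_j$ equal to $1$ near $x_j$ and vanishing near $x_i$. Then $\|\cK_j-\cK_{\chi_jV_j}\|\lesssim T^{1/2}$. Lemma~\ref{lem:loc} applies to $W=\cR\cK_{\chi_jV_j}\varphi$, and we conclude that $\|\cK_i\cK_j\|\to0$ as $T\to0$. Consequently, for small $T$,
\[
 \bigl\|I+\cK_v-(I+\cK_1)\cdots(I+\cK_J)\bigr\|\le\frac1{2C_*}.
\]
The product has an inverse of norm at most $C_*$. Hence $\|(I+\cK_v)^{-1}\|\le2C_*$.\qed

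\section{Existence and uniqueness theory}\label{sec5}

\subsection{The equations for the correction}

Let $\|b\|_{\cB_T}\le\rho_0$. We look for $(U,P)$ in the form
\[
 U=v\circ X+W,\qquad P=p_v\circ X+Q .
\]
By \eqref{u0dec} and Lemma~\ref{lem:int}, the initial condition becomes $W(0)=\bar w_0$.

Let $\theta$ be the angle from $n^\perp$ to $X'$, normalized by $\theta(0)=0$. The normal to $\Gamma(t)$ is $Zn/|X'|$ and its curvature is $(\kappa+\theta')/|X'|$. Moreover
\begin{equation}\label{angle}
 \partial_t\theta=-\hat n\cdot b',\qquad\text{where}\quad\hat n=Zn/|X'|^2 .
\end{equation}
As in \cite{SW}, we multiply the stress condition by a matrix that removes the pressure from the nonlinear terms. It then reads
\[
 Z^{-1}\bS_X(U,P)Zn=-\sigma(\kappa+\theta')|X'|^{-1}n .
\]
The divergence condition is $\div(Z^\top W)=0$. Subtracting the equation for $v\circ X$, we see that \eqref{NSX} is equivalent to the system
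\begin{equation}\label{sys}
\begin{aligned}
 \partial_tW-\div\bS(W,Q)+\cA_vW&=f_b-W\cdot\nabla_XW,&\div W&=\div g_b,\\
 \bS(W,Q)n+\sigma\theta'n&=h_b+h_b^0,&\partial_t\theta+n\cdot W'&=\ell_b+\ell_b^0,
\end{aligned}
\end{equation}
together with the kinematic condition
\begin{equation}\label{kin}
 b=v\circ X+W\qquad\text{on }\Gamma .
\end{equation}
The terms that are linear in $\mathbf w=(W,Q,\theta)$ are
\begin{align*}
 f_b&=\div_X\bS_X(W,Q)-\div\bS(W,Q)+\bigl(Ab+v-A(v\circ X)\bigr)\cdot\nabla W+\bigl(\nabla v-(\nabla v)\circ X\bigr)W,\\
 g_b&=(I-Z^\top)W,\\
 h_b&=\bS(W,0)n-Z^{-1}\bS_X(W,0)Zn+\sigma\bigl(1-|X'|^{-1}\bigr)\theta'n,\\
 \ell_b&=(n-\hat n)\cdot W',
\end{align*}
and the sources are
\[
 h_b^0=-Z^{-1}\bigl(\bS(v,p_v)\circ X\bigr)Zn-\sigma\kappa|X'|^{-1}n,\qquad\ell_b^0=-\hat n\cdot(v\circ X)' .
\]
Note that the last equation in \eqref{sys} and \eqref{kin} together give back \eqref{angle}. So the unknown $\theta$ is indeed the rotation angle.

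\begin{lem}\label{lem:nonlin}
Let $\cP_b\mathbf w=(f_b,g_b,h_b,\ell_b)$. Then $\cP_0=0$ and, for $s\in\{0,-\frac14\}$,
\[
 \|(\cP_{b_1}-\cP_{b_2})\mathbf w\|_{\cD^s}\lesssim\|b_1-b_2\|_{\cB_T}\|\mathbf w\|_{\cE^s}.
\]
The map $b\mapsto(0,0,h_b^0,\ell_b^0)\in\cD^0$ is bounded and Lipschitz, both with constant $C(e(T)+T^{3/4})$.
\end{lem}

\begin{proof}
Each term of $\cP_b\mathbf w$ is built from $\mathbf w$ and from coefficients that depend on $b$ in a Lipschitz way. We list the spaces involved; the products are estimated by \eqref{prod} and \eqref{mult}.

In the viscous and pressure terms of $f_b$, the coefficients belong to $L^\infty B^1$, and $\nabla W,Q\in L^1B^{1+s}$. Next, $Ab\in L^2B^1$ multiplies $\nabla W\in L^2B^s$. By Lemma~\ref{lem:int}, the coefficients
\[
 \sqrt t\,\bigl(v-A(v\circ X)\bigr)\in L^\infty B^1,\qquad\sqrt t\,\bigl(\nabla v-(\nabla v)\circ X\bigr)\in L^\infty B^0
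\]
are Lipschitz in $b$. They are paired with $t^{-1/2}W\in L^1B^{1+s}$.

For the divergence we have $g_b(0)=0$. Piola's identity gives $\div g_b=(I-Z):\nabla W\in L^1B^{1+s}$. Since the cofactor matrix is linear in dimension two,
\[
 \partial_tg_b=(I-Z^\top)\partial_tW-(\operatorname{cof}\nabla b)^\top W .
\]
In the last term, $\nabla b\in L^2B^0$ and $W\in L^2B^{1+s}$.

In $h_b$ and $\ell_b$ the coefficients belong to $\cM$, while $\nabla W$ and $\theta'$ belong to $\cH^s$ by Lemma~\ref{lem:emb}. Finally, the statement on the sources follows from Lemma~\ref{lem:bdry}, \eqref{mult} and \eqref{Hsmall}.
\end{proof}

\subsection{The fixed point argument}

Let $w_L$ be the restriction to $\Omega$ of the heat flow of an extension of $\bar w_0$ to $B^0_{2,1}(\R^2)$. It belongs to $E^0$. By \eqref{dini} and Lemma~\ref{lem:emb}, the nondecreasing function
\[
 \varepsilon(T)=e(T)+T^{3/4}+\|w_L\|_{E^0}
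\]
tends to zero with $T$. Since $\div w_L=\div(w_L-\bar w_0)$, we may apply Proposition~\ref{prop:lin} to $W-w_L$. This solves the linear problem with the initial value $W(0)=\bar w_0$, and adds $C\|w_L\|_{E^0}$ to the estimate.

We first solve \eqref{sys} for a given $b$ with $\|b\|_{\cB_T}\le\rho$, where $\rho\le\rho_0$. Consider the complete metric space of all $\mathbf w\in\cE^0$ with $W(0)=\bar w_0$ and $\|\mathbf w\|_{\cE^0}\le\rho$. To such a $\mathbf w$ we associate the solution of the linear problem whose data are the right-hand sides of \eqref{sys}. By \eqref{prod},
\[
 \|W_1\cdot\nabla_XW_2\|_{L^1B^0}\lesssim\|W_1\|_{L^2B^1}\|W_2\|_{L^2B^1}.
\]
Together with Lemma~\ref{lem:nonlin}, this shows that our map is bounded by $C(\rho^2+\varepsilon(T))$ and has Lipschitz constant $C\rho$. We choose first $\rho$ and then $T$ small. We obtain a unique fixed point $\mathbf w[b]=(W[b],Q[b],\theta[b])$, and
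\begin{equation}\label{wb}
 \|\mathbf w[b]\|_{\cE^0}\lesssim\varepsilon(T),\qquad\|\mathbf w[b_1]-\mathbf w[b_2]\|_{\cE^0}\lesssim\varepsilon(T)\|b_1-b_2\|_{\cB_T}.
\end{equation}

Next, let $\mathcal T(b)$ be the harmonic extension of the trace of $v\circ X+W[b]$ on $\Gamma$. By Lemma~\ref{lem:bdry} and \eqref{wb}, the map $\mathcal T$ is bounded and Lipschitz on the ball $\|b\|_{\cB_T}\le\rho$, both with constant $C\varepsilon(T)$. For small $T$ it has a unique fixed point $b$ in this ball, and $\|b\|_{\cB_T}\le\rho/2$. All these conclusions remain true on any shorter time interval.

\subsection{Proof of Theorem~\ref{thm:main}}

\noindent{\bf Existence part.}
The fixed point $b$ and $\mathbf w[b]$ satisfy \eqref{sys} and \eqref{kin}. By Lemma~\ref{lem:int}, the triple $(b,U,P)$ is a solution in the sense of Definition~\ref{def:sol}. Condition \eqref{class} follows from \eqref{vOs}, because $\|\nabla(u-v)\|_{L^2(\Omega(t))}\lesssim\|W\|_{B^1}$ and $W\in L^2B^1$.

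\medskip\noindent{\bf Uniqueness part.}
Let $(\tilde b,\tilde U,\tilde P)$ be another solution satisfying \eqref{class}. Let $t_0\in[0,T]$ be the largest time such that the two solutions agree on $(0,t_0)$, and assume that $t_0<T$. We work on $(0,T')$, where $T'>t_0$ is so close to $t_0$ that $\|\tilde b\|_{\cB_{T'}}\le\rho$.

Define $\tilde{\mathbf w}=(\tilde W,\tilde Q,\tilde\theta)$ from this solution as above. By Lemma~\ref{lem:int} we have $\tilde W\in E^{-1/4}$, $\tilde W(0)=\bar w_0$ and $\tilde Q\in L^1B^{3/4}$. If $\sigma>0$, then \eqref{angle} gives $\tilde\theta\in\Wz B^{1/2}(\Gamma)$, and the stress condition gives $\tilde\theta'\in L^1B^{1/4}(\Gamma)$. Thus $\tilde{\mathbf w}\in\cE^{-1/4}$.

Both $\tilde{\mathbf w}$ and $\mathbf w_*=(W_*,Q_*,\theta_*):=\mathbf w[\tilde b]$ solve \eqref{sys} with the same $\tilde b$, the same sources and the same initial value. The difference of their quadratic terms is
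\[
 (\tilde W-W_*)\cdot\nabla_{\tilde X}\tilde W+W_*\cdot\nabla_{\tilde X}(\tilde W-W_*).
\]
By \eqref{class} and \eqref{vOs}, we have $\|\nabla\tilde W\|_{L^2}\le\tilde\eta_1+t^{-1/2}\tilde\eta_2$, with $\tilde\eta_1,\tilde\eta_2$ as in the theorem. We now use the last product rule in \eqref{prod}, Lemma~\ref{lem:nonlin} and Proposition~\ref{prop:lin}, all with $s=-\frac14$. They give
\begin{equation}\label{uniq}
 \|\tilde{\mathbf w}-\mathbf w_*\|_{\cE^{-1/4}}\lesssim\Bigl(\rho+\varepsilon(T)+\|\tilde\eta_1\|_{L^2(0,T')}+\|\tilde\eta_2\|_{L^\infty(0,T')}\Bigr)\|\tilde{\mathbf w}-\mathbf w_*\|_{\cE^{-1/4}}.
\end{equation}
If $t_0=0$, the last two terms in the parentheses tend to zero with $T'$. If $t_0>0$, then $\nabla\tilde W\in L^2L^2$, and we may take $\tilde\eta_2=0$ and $\tilde\eta_1=\|\nabla\tilde W\|_{L^2}$. In that case $\|\tilde\eta_1\|_{L^2(0,T')}\le C\varepsilon(T)+o(1)$ as $T'\to t_0$.

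The constant in \eqref{uniq} does not depend on the second solution. We may therefore assume that $\rho$ and $T$ were chosen small enough for \eqref{uniq} to force $\tilde{\mathbf w}=\mathbf w[\tilde b]$ when $T'$ is close to $t_0$. Then \eqref{kin} says that $\tilde b$ is a fixed point of $\mathcal T$ on $(0,T')$, so that $\tilde b=b$. The two solutions agree on $(0,T')$, which contradicts the definition of $t_0$.

\medskip\noindent{\bf Continuous dependence.}
We assume, as we may, that the smallness conditions on $\rho$ and $T$ hold with room to spare. The constants of Section~\ref{sec3} are uniform in $k$. By \eqref{dini} we have $e_k(T')\le e(T')+C\|\mu_k-\mu\|$ for all $T'$. By Lemma~\ref{lem:mirror}, $\bar w_{0,k}\to\bar w_0$ in $B^0$.

We claim that $\sup_{0<t\le1}t\|\omega_k(t)-\omega(t)\|_{L^\infty}\to0$. Along times that tend to zero this is Lemma~\ref{lem:short}. Along times bounded away from zero it follows from the continuity result of \cite{GG} and \eqref{vq}.

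Interpolating with \eqref{vq}, we deduce that $\|v_k-v\|_*\to0$. So Proposition~\ref{prop:lin} holds for $v_k$ on the same interval, and the solution operators converge in norm. For large $k$ both fixed point arguments therefore apply on $(0,T)$, with uniform contraction constants.

It remains to check that the right-hand sides of \eqref{sys} and \eqref{kin} converge for fixed $b$ and $\mathbf w$. The same interpolation shows that the coefficients of $f_b$ converge in the norms of Lemma~\ref{lem:int}. For the boundary terms we return to the dyadic decomposition in the proof of Lemma~\ref{lem:bdry}. Each piece converges. The pieces with $t_l\le T'$ contribute at most $C(e_k(T')+e(T'))$, which is small if $T'$ is small and $k$ is large.

It follows that $b_k\to b$ in $\cB_T$ and $\mathbf w_k\to\mathbf w$ in $\cE^0$. In particular $W_k\to W$ in $C([0,T];B^0)$. The functions $v_k\circ X_k$ converge to $v\circ X$ in $B^{-1/4}$ for each $t$. By the proof of Lemma~\ref{lem:int} they are equicontinuous in that space. Hence $U_k\to U$ in $C([0,T];B^{-1/4})$.\qed

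\section{Additional properties of the solution}\label{sec6}

We finally prove Proposition~\ref{prop:add}. Since $\nabla b\in L^1B^1$, the matrix $\nabla X$ is continuous on $[0,T]\times\overline\Omega$. This gives the first assertion. If $\sigma>0$, then $\theta'\in L^1B^{1/2}(\Gamma)$, so the curvature $(\kappa+\theta')/|X'|$ belongs to $L^1L^\infty(\Gamma)$.

The correction $W$ is bounded in $B^0\subset L^2$. Moreover $|v|\lesssim M$, and the squared $L^2$ norm of $M(t)$ on a bounded set is $O(1+|\log t|)$. This gives the bound on the kinetic energy.

Next, $\nabla_XW\in L^1B^1\subset L^1C(\overline\Omega)$. By \eqref{hb1}, we also have $\|\nabla v\|_{L^\infty(\Gamma(t))}\lesssim m(t)/t$, which is integrable by \eqref{dini}. So $\|\nabla u\|_{L^\infty(\Gamma(t))}$ is integrable in time.

Finally, if $\mu$ has an atom $\alpha_i\delta_{x_i}$, then $x_i\in\Omega(t)$ for small $t$, and Lemma~\ref{lem:short} gives $4\pi t\,\omega(t,x_i)\to\alpha_i$. Hence $\|\nabla v\|_{L^\infty(\Omega(t))}$ is not integrable at $t=0$. Since $\|\nabla(u-v)\|_{L^\infty(\Omega(t))}$ is integrable, $\|\nabla u\|_{L^\infty(\Omega(t))}$ is not.\qed

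\end{document}
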